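\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\def\defit{\bf }
\def\reals{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Nonobtuse triangulations in three dimensions]
{Nonobtuse triangulations of polynomial size in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any $n$ points, segments and triangles in $\reals^3$ with
$B$-bit integer coordinates have a conforming triangulation by
$(n+B)^{O(1)}$ nonobtuse tetrahedra (all dihedral angles $\le 90^\circ$).
Thus the size of the mesh is polynomial in the length of the input, however
small the angles and gaps in the input are. This is false for every angle
bound below $90^\circ$. The result is a three-dimensional counterpart of
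Bishop's polynomial bound for planar straight line graphs, although our
bound depends on $B$ as well as $n$. All the tetrahedra we use are path
simplices, so the mesh is also Delaunay.
\end{abstract}

\maketitle

\section{Introduction} \label{Intro}

In this paper a {\defit piecewise linear complex} (or PLC) is a finite
collection of points, segments and triangles in $\reals^3$. A
{\defit conforming triangulation} of a PLC is a face-to-face decomposition
of a cube into tetrahedra, such that every member of the PLC is a union of
vertices, edges and faces of the decomposition. New vertices may be placed
anywhere. A tetrahedron is {\defit nonobtuse} if its six dihedral angles are
at most $90^\circ$. The basic example is a {\defit path simplex}, whose
vertices can be ordered $v_0,\dots,v_k$ so that the {\defit legs}
$v_i-v_{i-1}$ are pairwise perpendicular. We ask how many nonobtuse
tetrahedra a conforming triangulation needs.

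The value $90^\circ$ is the smallest for which an efficient answer is
possible. In a nonobtuse tetrahedron each face angle is bounded by a
dihedral angle (see \cite{ESU}). If all dihedral angles are at most
$90^\circ-\epsilon$, then all face angles are at least $2\epsilon$, and a
single $1\times 2^B$ rectangle in the input forces a number of elements
that is exponential in $B$.

In the plane the problem has a long history. Existence goes back to Burago
and Zalgaller \cite{BZ}; see also Baker, Grosse and Rafferty \cite{BGR}.
Bern, Mitchell and Ruppert \cite{BMR} gave a linear bound for polygons, and
Bishop \cite{Bishop} proved that $O(n^{2.5})$ nonobtuse triangles suffice
for any planar straight line graph with $n$ vertices. This also improved
the bound of Edelsbrunner and Tan \cite{ET} for conforming Delaunay
triangulations.

In three dimensions, Bern, Chew, Eppstein and Ruppert \cite{BCER} showed
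that $n$ points have a nonobtuse triangulation of size $O(n^2)$, but their
meshes do not conform to segments or faces. Acute triangulations have been
found for space and slabs \cite{ESU} and for particular solids such as the
cube \cite{KPP}, \cite{VHZG}; the survey \cite{BKKS} describes other special
cases. The meshes of Mitchell and Vavasis \cite{MV} conform to arbitrary
polyhedra, but may have obtuse angles and exponential size. We prove:

\begin{thm} \label{Main}
Every PLC with $n$ members, whose vertices have integer coordinates bounded
by $2^B$ in absolute value, has a conforming triangulation by
$(n+B)^{O(1)}$ path tetrahedra. In particular, it has a conforming nonobtuse
triangulation of this size.
\end{thm}

The exponent is an absolute constant; it is large and we do not estimate
it. We do not obtain a bound in terms of $n$ alone, as \cite{Bishop} does in
the plane. Whether the dependence on $B$ can be removed is left open.

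On a nonobtuse mesh the piecewise linear stiffness matrix of the Laplacian
has no positive entries off the diagonal, and this gives the discrete
maximum principle \cite{CR}. Applying Theorem \ref{Main} to the boundary of
a polyhedron, we get

\begin{cor}
Every polyhedron with $n$ vertices and $B$-bit integer coordinates has a
nonobtuse triangulation of size $(n+B)^{O(1)}$. Linear finite elements for
the Laplacian satisfy the discrete maximum principle on this mesh.
\end{cor}

The circumcenter of a path simplex is the midpoint of its longest edge.
Hence the circumcenters of two adjacent path tetrahedra lie (weakly) on their
own sides of the common face. This implies the local Delaunay condition, and
so we also have

\begin{cor}
Every PLC as in Theorem \ref{Main} has a conforming Delaunay triangulation of
size $(n+B)^{O(1)}$.
\end{cor}

Conforming Delaunay meshes in $\reals^3$ were constructed in \cite{MMG} and
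\cite{CCY}, without a polynomial bound.

We deduce Theorem \ref{Main} from a statement about planes. Given a finite
set of planes, a {\defit line} or a {\defit vertex} will always mean one that
is an intersection of some of them. The planes, lines and vertices are the
{\defit flats}. The set is {\defit $\Delta$-separated} if disjoint flats are at
least $1/\Delta$ apart, and any two lines or planes that meet, neither
containing the other, make an angle of at least $1/\Delta$.

\begin{thm} \label{Planes}
Suppose $n$ planes are $\Delta$-separated, meet the cube $[-1,1]^3$, and
include the planes of its faces. Then the cube has a triangulation by
$(n+\log\Delta)^{O(1)}$ path tetrahedra, none of whose interiors meets any
of the planes.
\end{thm}

To obtain Theorem \ref{Main}, cut out each member of the PLC by at most four
planes with $O(B)$-bit integer coefficients, scale by $2^{-B}$, and add the
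faces of the cube. The squared distances and the squared sines of the angles
between flats are rationals with $O(B)$ bits, so $\Delta=2^{O(B)}$ works.

Several ingredients come from earlier work. From \cite{Bishop} we take the
formulation of the Bern--Mitchell--Ruppert theorem and the idea of crossing
thin regions by paths that identify their sides isometrically. Subdivision
by circumcenters is classical; for the weighted version see \cite{Glick}.
Perturbing weights to remove degeneracies is borrowed from sliver
exudation \cite{CDEFT}, and protecting vertices by balls from \cite{MMG}.
The tangential vectors of Section \ref{Adapted} are suggested by Lipschitz
stratifications \cite{Most}.

Section \ref{Centered} reduces the problem to a condition that is stable
under perturbation, and Section \ref{Overview} outlines the proof. Sections
\ref{Adapted} and \ref{Sweep} construct a family of surfaces that sweeps
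through space. Sections \ref{Surface}--\ref{Fine} mesh these surfaces, and
Sections \ref{Layers} and \ref{Finish} fill in the space between them.

\section{Centered triangulations} \label{Centered}

Give each vertex $v$ of a triangulation a real {\defit weight} $w(v)$. The
{\defit power} of $x$ with respect to $v$ is $|x-v|^2-w(v)$. The
{\defit center} $c(\sigma)$ of a simplex $\sigma$ is the point of its affine
hull that has the same power with respect to all its vertices. It projects
orthogonally onto the center of each face. We say $\sigma$ is
{\defit centered with margin $\mu>0$} if, for $\sigma$ and each of its faces,
all barycentric coordinates of the center are at least $\mu$.

\begin{lemma} \label{flags}
A triangulation by centered tetrahedra can be refined to a triangulation by
$24$ times as many path tetrahedra.
\end{lemma}

\begin{proof}
Take the barycentric subdivision, using centers in place of barycenters. For
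a flag $\sigma_0\subset\dots\subset\sigma_3$, the vector
$c(\sigma_i)-c(\sigma_{i-1})$ is perpendicular to $\sigma_{i-1}$, and hence to
all the earlier legs.
\end{proof}

We need to know that centeredness survives perturbation, even for very thin
simplices. Throughout, $c$ and $C$ are positive absolute constants. A simplex
of dimension at most three is {\defit $A$-tame} if it has a spanning tree of
edges $E_i$ such that
$$ |E_i\cdot E_j|\le A\min(|E_i|,|E_j|)^2 $$
and the unit vectors $E_i/|E_i|$ have Gram determinant at least $1/2$.

\begin{lemma} \label{stable}
Suppose $\sigma$ is $A$-tame. If $x=\sum t_jE_j$ and
$|x\cdot E_i|\le\epsilon|E_i|^2$ for all $i$, then $|t_j|\le CA^2\epsilon$.
Consequently, if $p$ lies in the affine hull of $\sigma$ and its powers at the
two ends of each $E_i$ differ by at most $\epsilon|E_i|^2$, then the barycentric
coordinates of $p$ and $c(\sigma)$ differ by at most $CA^2\epsilon$.
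\end{lemma}

\begin{proof}
The matrix $(E_i\cdot E_j/|E_i|^2)$ has entries bounded by $A$ and determinant
at least $1/2$, so Cramer's rule gives the first claim. For the second, the
difference of powers along $E_i$ is $\pm2(p-c(\sigma))\cdot E_i$.
\end{proof}

An ordered simplex is an {\defit $\epsilon$-path simplex} if its legs
$E_i=v_i-v_{i-1}$ satisfy $|E_i\cdot E_j|\le\epsilon\min(|E_i|,|E_j|)^2$ for
$i\ne j$. The {\defit slope} of the $i$th leg is
$s_i=(w(v_i)-w(v_{i-1}))/|E_i|^2$.

\begin{lemma} \label{slopes}
If the slopes of an $\epsilon$-path simplex lie in $[-\frac12,\frac12]$ and
satisfy $s_{i+1}-s_i\ge\mu$, and $\epsilon\le c\mu$, then the simplex is centered
with margin $c\mu$.
\end{lemma}

\begin{proof}
Put $t_i=(1-s_i)/2$. The point $v_0+\sum t_iE_i$ has barycentric coordinates
$1-t_1,\,t_1-t_2,\,\dots,\,t_k$, and its powers at the ends of $E_i$ differ by at
most $C\epsilon|E_i|^2$. Apply Lemma \ref{stable}. A face is a
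$C\epsilon$-path simplex whose slopes are, up to $C\epsilon$, averages of
consecutive $s_i$, so the same argument applies to it.
\end{proof}

\begin{lemma} \label{cone}
Let $\mu$ be small. Suppose $\tau$ is centered with margin $\mu$, its vertices
lie on the unit sphere, and its squared diameter and its weights are at most
$\mu^3$ in absolute value. Suppose the circumcenters of $\tau$ and its faces
have barycentric coordinates bounded by $2$. If the origin has weight
$1-2\mu^2$, then the cone from the origin over $\tau$ is centered.
\end{lemma}

\begin{proof}
The circumcenter $o$ of $\tau$ is the foot of the perpendicular from the
origin, so the center of the cone is $c(\tau)-to$ for some $t$. Equating powers
gives $t=\mu^2+O(\mu^3)$. This point is $1-t$ times
$c(\tau)+\frac t{1-t}(c(\tau)-o)$, which is interior to $\tau$. The same holds
for each face of $\tau$.
\end{proof}

\section{Overview of the proof of Theorem \ref{Planes}} \label{Overview}

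By Lemma \ref{flags} it suffices to find a centered triangulation. We first
remove a small region, called a lens, around each vertex. The rest of space
is swept by the level surfaces of a function whose gradient is tangent to
every plane. We keep polynomially many of these surfaces and call them
alternately coarse and fine.

Each coarse surface gets a centered mesh. Where two planes are very close,
this mesh uses long thin triangles, so its size does not depend on the width of
the gap. Each fine surface gets a much finer mesh that contains the dual graphs
of both its coarse neighbors. We then join every coarse simplex to the fine
simplices in its dual cell. If the surfaces are far apart compared to the mesh
size, suitable weights make these tetrahedra centered. No coarse mesh is
a refinement of the previous one, so complexity does not accumulate during
the sweep.

Let $L=n+\log_2\Delta$; we may assume $L$ is large. The letter $K$ denotes
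a quantity bounded by $L^C$. It may change from line to line and may depend on
parameters already chosen, but never on those chosen later. A {\defit small}
parameter is one of the form $L^{-C}$ with $C$ sufficiently large in terms of
the earlier choices. The last parameter chosen is the step $\delta$ of the
sweep. All constructions are local. We carry them out in the whole of
$\reals^3$ and keep the part inside the cube.

Put $r_0=2^{-2L}$ and $r_1=2^{-5L}$. The ball of radius $10r_0$ about a vertex
meets only planes through that vertex. If a point of a line is at least $r_0$
from the vertices, the ball of radius $10r_1$ about it meets only planes
containing the line. Let $V$ consist of the vertices and the endpoints of the
common perpendiculars of pairs of skew lines, and define
$$ r(x)=\min\bigl(1,\max(r_0,\dist(x,V))\bigr),\qquad
   s(x)=\min\bigl(r(x),\dist(x,\text{lines})\bigr). $$

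\section{Adapted functions} \label{Adapted}

In this section all points are at least $r_0/4$ from the vertices.

\begin{lemma} \label{angles}
Two lines, or a line and a plane, that pass within $t$ of $x$ make an angle of
at most $Ct/r(x)$. Two planes that pass within $t$ of $x$, and meet in a line at
distance $D$ from $x$, make an angle of at most $Ct/D$.
\end{lemma}

\begin{proof}
The second claim is elementary. For the first, assume $t\le r/100$ and that the
flats are not parallel. If they meet, they do so at a vertex, at least $r/4$
from $x$. Otherwise they are skew lines. Then $2t\ge1/\Delta$, so $r>r_0$, and
the ends of their common perpendicular are at least $r$ from $x$. In both cases
their distance apart near $x$ is at least $cr$ times the sine of the angle.
\end{proof}

A vector $Y$ is {\defit tangential at $x$} if $|Y|\le K$ and, for every line
or plane $F$, the component of $Y$ normal to $F$ is at most $K\dist(x,F)/r(x)$.
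There are $O(n^2)$ lines, so a random unit vector has inner product at least
$1/K$ in absolute value with all their directions. We use such a vector as the
$x_1$-axis.

\begin{lemma} \label{tangential}
At every point there is a tangential vector $Y$ with $Y_1=1$.
\end{lemma}

\begin{proof}
Let $P$ be the nearest plane. If $s/r$ is less than a small constant $1/K$, let
$Y$ be the projection to $P$ of the direction of the nearest line. Otherwise
let $Y$ be the direction of any line in $P$. In either case $|Y_1|\ge1/K$, and
we normalize. The condition for lines follows from Lemma \ref{angles} in the
first case and is trivial in the second. Let $P'$ be a plane at distance $t$
that meets $P$ in a line at distance $D$. The component of $Y$ normal to that
line is at most $KD/r$ and the angle between the planes is at most $Ct/D$. So
the component normal to $P'$ is at most $Kt/r$.
\end{proof}

A function is {\defit regular} if its gradient is bounded by $K/r$ and is
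locally Lipschitz with constant $K/r^2$. It is {\defit adapted} if, in addition,
its gradient is parallel to each plane at the points of that plane. The gradient
is then also parallel to each line along that line.

\begin{lemma} \label{adapt}
Let $z_0$ be regular and let $\eta$ be small. Outside the balls of radius $r_0/2$
about the vertices there is an adapted function $z_1$, with constants depending
on $\eta$, such that $|z_1-z_0|\le\eta$ and $|Y\cdot\nabla(z_1-z_0)|\le\eta/r$ for
all tangential $Y$.
\end{lemma}

\begin{proof}
We correct $z_0$ first near the lines and then near the planes. Both corrections
have the form
\begin{equation} \label{patch}
\sum_p\psi_p\,(z_p-z),\qquad \psi_p=\chi_p\prod_{q<p}(1-\chi_q),
\end{equation}
where $z$ is the current function, $p$ runs over an ordered net, $\chi_p$ is a
cutoff function and $z_p$ is a local solution. At most $K$ of the cutoffs are
nonzero at any point.

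\smallskip
{\it Lines.} Choose small $a$, and then small $b$. On each line $\ell$ take a net
of points $p$ with spacing $ar/2$. Consider the cylinder about $\ell$ with center
$p$, half-length $2ar$ and radius $2br$. Write the lines that meet it as
$p_i+\reals e_i$, where $p_i-p\perp\ell$ and the $e_i$ are nearly equal unit
vectors. Let $d_{ij}=|p_i-p_j|$. By Lemma \ref{angles}, $|e_i-e_j|\le Cd_{ij}/r$,
so distances between the lines change by factors $1+O(a)$ along the cylinder.

Let $A_i(x)=c_i+e_i\cdot(x-p_i)$, with $c_i=0$ for $\ell$ itself. Choose the other
constants so that $A_i(p_j)=A_j(p_j)$ whenever $p_i$ is the parent of $p_j$ in a
minimum spanning tree rooted at $p$. The tree path between any $p_i$ and $p_j$ has
at most $K$ edges, none longer than $d_{ij}$. Hence $|A_i-A_j|\le Kd_{ij}^2/r$ at
$p_j$. Since $1-e_i\cdot e_j\le Cd_{ij}^2/r^2$, the same bound holds along the $j$th
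line. By Whitney's extension theorem \cite[Chapter VI]{Stein}, there is a function
$t$ on the cylinder that agrees with $A_i$ to first order along the $i$th line, and
whose gradient is Lipschitz with constant $K/r$. If $e$ is the direction of $\ell$,
then $\nabla t=e+O(Kb)$.

Put $z_p=z_0(p+te)$. Let $\chi_p$ be a cutoff in $t$ at scale $ar$, times a cutoff in
the distance to $\ell$. By the pigeonhole principle the second factor can drop from
$1$ to $0$ in a shell of thickness $br/K$, between radii $br$ and $2br$, that contains
no line. Then the gradients of $z_p$ and $\chi_p$ are parallel to each line along that
line. Since $\sum\psi_p=1$ near the lines, the corrected function $z'$ has the same
property. A tangential $Y$ is within $Kb$ of a multiple of $e$, so
$$ |z_p-z_0|\le Kb,\qquad |Y\cdot\nabla(z_p-z_0)|\le Kb/r,\qquad
   |Y\cdot\nabla\chi_p|\le K/(ar). $$
Thus the correction is at most $Kb$, and its derivative along $Y$ is at most
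$Kb/(ar)$.

\smallskip
{\it Planes.} From now on $K$ may depend on $a$ and $b$. The component of
$\nabla z'$ normal to a line at distance $D$ is at most $KD/r^2$. By Lemma
\ref{angles}, it follows that on each plane the normal derivative of $z'$ is at most
$Ks/r^2$.

Choose small $a'$, and then small $b'$. On each plane $P$, off the lines, take a net
with spacing $a's/2$. Consider the flat cylinder with center $p$, radius $2a's$ in
$P$, and half-height $2b's$. The planes that meet it are disjoint within distance $s$
of $p$, make angles $O(b')$, and have heights over $P$ that change by factors
$1+O(a')$. Define a map $u$ from the cylinder to $P$ by following a path. Between
consecutive planes the path is a circular arc about their common line (or a
perpendicular segment if they are parallel), and beyond the outermost planes it is a
perpendicular segment. The map $u$ is $C^1$ across each plane, with zero normal
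derivative there. Its derivative is within $Cb'$ of the orthogonal projection and is
Lipschitz with constant $K/s$.

Put $z_p=z'\circ u$. Let $\chi_p$ be a cutoff in $u$ at scale $a's$, times a cutoff in
the height that is constant near each plane. We claim
\begin{equation} \label{three}
|\nabla(z_p-z')|\le Ks/r^2,\qquad |z_p-z'|\le Kb's^2/r^2,\qquad
\operatorname{Lip}(\nabla z_p)\le K/r^2 .
\end{equation}
The first estimate holds on $P$. Along a path, $\nabla z_p$ is carried by the
rotations. A rotation by $\theta$ about a line at distance $D\ge s/2$ moves it by at
most $\theta KD/r^2$, and $\theta D$ is the length of the arc. This gives the first
estimate, and integrating along the path gives the second. Between two planes $z_p$ is
invariant under rotation. So its Hessian consists of a rotated copy of the Hessian of
$z'|_P$, and one further entry, bounded by $1/D$ times the component of $\nabla z_p$
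normal to the axis. This gives the third estimate.

By (\ref{three}), the correction (\ref{patch}) is regular and vanishes to first order on
the lines. The new function $z_1$ has zero normal derivative on every plane, so it is
adapted. A tangential $Y$ is within $Kb'$ of being parallel to $P$. Hence
$|Y\cdot\nabla(z_p-z')|\le Kb'/r$ and $|Y\cdot\nabla\chi_p|\le K/(a's)$, and the
derivative of the correction along $Y$ is at most $Kb'/(a'r)$.
\end{proof}

\section{Lenses and the sweep} \label{Sweep}

Near a vertex we use the vertex as origin and $r_0$ as the unit of length, and write
$R=|x|$. Suppose $\gamma$ is a finite union of disjoint closed $C^{1,1}$ curves on the
unit sphere. Suppose it has a tubular neighborhood of width $1/K$, stays $1/K$ away from
the lines, and crosses the planes at right angles. Near $\gamma$ we use the coordinates
$(R,y,u)$, where $y$ is signed spherical distance from $\gamma$ and $u$ is arclength
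along it. These coordinates are orthogonal, and the planes are level sets of $u$.

For small $\varrho$, the {\defit ridge} is the set
$$ |y|\le\varrho,\qquad 1\le R\le1+\varrho,\qquad
   (|y|-\varrho)^2+(R-1-\varrho)^2\ge\varrho^2 , $$
and the {\defit lens} is the union of the ridge and the unit ball. The two curved sides of
the ridge are its {\defit bands}. Each is tangent to the sphere along one edge and to the
cone over $\gamma$ along the other. The three curves that bound the bands are the
{\defit seams}. On each side of the cone over $\gamma$, the boundary of the lens and the
part of the cone outside the lens together form a $C^{1,1}$ surface. Call these surfaces
$S^+$ and $S^-$.

\begin{lemma} \label{sweep}
There is a curve $\gamma$ at each vertex such that, for small $\varrho$ and then small
$\delta$, there is a continuous function $z$ on the complement of the open lenses with the
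following properties. Near each lens, $z$ is constant on $S^+\cup S^-$, with value in
$4\delta\mathbb Z$, and increases from the $S^-$ side to the $S^+$ side. Between consecutive
levels in $4\delta\mathbb Z$, $z$ is adapted and $|\nabla z|\ge1/(Kr)$, and it extends with
these properties to distance $r/K$ beyond those levels. The constant $K$ does not depend on
$\delta$.
\end{lemma}

\begin{proof}
Choose $M$, and then $a/r_0$, to be large powers of $L$. For $v\in V$ put
$$ \rho_v^2=a^2+(x_1-v_1)^2+\frac{(x_2-v_2)^2+(x_3-v_3)^2}{M^2},\qquad
   g_v=\log\frac{\rho_v}a , $$
$$ z_v=\frac{(x_1-v_1)(1+g_v)}{\rho_v},\qquad z_0=x_1+\sum_{v\in V}z_v . $$
Then $z_0$ is regular. Differentiating gives $\partial_1z_v\ge1/\rho_v$, and
$|\partial_jz_v|\le g_v/(M\rho_v)$ for $j=2,3$. Let $Y$ be as in Lemma \ref{tangential}. If
$\rho_v\le2^L$ then $g_v\le CL$, so $Y\cdot\nabla z_v\ge1/(2\rho_v)$ by the choice of $M$. The
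remaining terms are negligible compared with $Y_1=1$. Hence $Y\cdot\nabla z_0\ge1/(Kr)$.
Lemma \ref{adapt} gives an adapted $z_1$ with the same property.

Now fix a vertex. Within $10r_0$ of it we have $|\nabla z_0|\le K/a$, $|D^2z_0|\le K/a^2$ and
$Y\cdot\nabla z_0\ge1/(4a)$, with $K$ independent of $a$. Pass to the local units, and
normalize $z_0$ and $z_1$ by the same affine change of values. Then for $1/2\le R\le10$, $z_1$
is as close as we wish to a linear function $\ell$ with $|\ell|\le K$ and $\ell(Y)\ge1/5$. The
closeness holds both for values and for derivatives along tangential vectors.

Let $z_2(x)=Rz_1(x/R)$. This is adapted. On the unit sphere
$\nabla z_2=\nabla z_1+(z_1-x\cdot\nabla z_1)x$, and the last coefficient is small because $x$
is tangential at $x$. Dilation preserves tangential vectors, so $z_2$ is close to $\ell$ in
the same sense as $z_1$. Interpolating by a cutoff in $R$ on $[4,5]$, we may therefore assume
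that our function equals $z_2$ for $R\le4$.

Let $\gamma$ be the zero set of $z_2$ on the unit sphere. Wherever $|z_2|$ is small on the
sphere, its gradient along the sphere is at least $1/K$. That gradient is also tangent to the
planes and vanishes on the lines. So $\gamma$ has the properties required above.

Consider the side $z_2>0$, and let $D$ be the distance to $S^+$. Near $S^+$ this function is
$C^{1,1}$, and it has zero normal derivative on the planes because they are perpendicular to
$S^+$. Choose a small $\kappa$ so that $\kappa D\le z_2$, and replace $z_2$ by
$$ z=z_2-\chi_1(D)\chi_2(R)\,(z_2-\kappa D). $$
Here $\chi_1$ decreases from $1$ to $0$ in a thin neighborhood of $S^+$, and $\chi_2$ decreases
from $1$ to $0$ on $[2,3]$. Differentiate along $\partial_R$, $\partial_R+\partial_y$ or
$\partial_y$, according as the nearest point of $S^+$ is on the sphere, the band or the cone.
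In each case $z_2$ and $D$ increase at rate at least $1/K$, and $\chi_1\chi_2$ does not
increase. Hence $|\nabla z|\ge1/K$. Using signed distance extends $z$ across $S^+$. The other
side is treated in the same way.

Finally, return to the original normalization and add a constant of size at most $4\delta$,
cut off on $6\le R\le7$, to put the value on the lens in $4\delta\mathbb Z$.
\end{proof}

The level sets of $z$ at multiples of $\delta$ are the {\defit sections}. A section is
{\defit coarse} if its level is an even multiple of $\delta$, and {\defit fine} otherwise. A
coarse section is {\defit even} if its level is in $4\delta\mathbb Z$, and {\defit odd}
otherwise. A section through a lens has two sheets there, $S^+$ and $S^-$, which we treat
separately. The unit normal $\nu=\nabla z/|\nabla z|$ is Lipschitz with constant $K/r$ and is
tangent to all planes and lines. Its flow lines connect consecutive sections.

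A plane meets a section in curves called {\defit traces}. The part of a section between two
neighboring traces is a {\defit gap}.

\section{Meshing a surface} \label{Surface}

We use the following theorem of Bern, Mitchell and Ruppert \cite{BMR}, in the form given in
\cite[Theorem 2.1]{Bishop}.

\begin{thm} \label{BMRthm}
Divide the sides of a triangle into segments. Suppose that the open disks having these segments
as diameters contain no endpoint of a segment, and that no interior point of the triangle lies
in three of the disks. Then the triangle has a triangulation by right triangles whose boundary
vertices are exactly the endpoints and midpoints of the segments.
\end{thm}

Let $S$ be a $C^{1,1}$ surface, $\Gamma$ a locally finite union of arcs on $S$ that contains
$\partial S$, and $h$ a positive function. We say $\Gamma$ is
{\defit $(m,\epsilon)$-rectilinear at scale $h$} if the following hold in the ball of radius
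$h/\sqrt\epsilon$ about each point of $S$.
\begin{enumerate}
\item $S$ is a single sheet with curvature at most $\epsilon^2/h$, and $h$ varies by a factor of
at most $1+\epsilon$.
\item $\Gamma$ consists of at most $m$ disjoint {\defit rails}, with tangents within $\epsilon$ of
some direction, and at most one {\defit transversal}, with tangents within $\epsilon$ of the
perpendicular direction. Arcs end only on $\partial S$.
\item Wherever two neighboring rails are at distance $d\le2h$, there is a plane such that, over a
length $10h$, both rails and the normal of $S$ between them are parallel to it within angle
$\epsilon d/h$. A transversal crossing there is perpendicular to this plane within the same angle.
\end{enumerate}

A {\defit channel} will be a part of the strip between two neighboring rails, of width at most
$1.1h$. It has a {\defit standard mesh with $N$ layers} if it is cut into approximate rectangles by
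perpendicular cross-cuts about $h/N$ apart and by $N$ layers of equal width, and each rectangle is
cut into eight triangles by joining its center to its corners and the midpoints of its sides. The
edges that run perpendicularly across the channel are {\defit cross edges}.

All our weights on surfaces are given by one formula. A vertex that is the midpoint of an edge or the
center of a rectangle has a value $f$, the squared radius of that edge or rectangle. Other vertices
have $f=0$. We put
\begin{equation} \label{weights}
w=\frac{f^2}{100h^2}.
\end{equation}
Along a path simplex whose squared legs are the increments of $f$, a leg from $f$ to $f'$ has slope
$(f+f')/(100h^2)$, so the slopes increase. In a column of channel rectangles joined along their long
sides, we use a single value of $h$ and a single value for the length of the long sides. This keeps
the slopes of cross edges accurate, however short those edges are.

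\begin{lemma} \label{mesh}
For every sufficiently large even $N$ there are $\mu,\epsilon_0>0$ with the following property. If
$\Gamma$ is $(m,\epsilon)$-rectilinear at scale $h$ and $\epsilon\le\epsilon_0m^{-6}$, then $S$ has an
inscribed triangulation in which the arcs of $\Gamma$ become edge paths, and such that:
\begin{enumerate}
\item every triangle is a $c\mu$-path simplex whose slopes lie in $[0,0.1]$ and increase by at least
$\mu$, with $c$ as in Lemma \ref{slopes};
\item every place where neighboring rails are within $0.9h$ lies in a channel, and each channel has a
standard mesh with $N$ layers;
\item all edges have length at most $4h$, and all except the cross edges have length at least $\mu h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ be a small absolute constant. The ratio of the width of a strip to $h$ changes by only
$O(\sqrt\epsilon)$ over one of the balls. Each time it passes between $1-\beta$ and $1+\beta$, we begin
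or end a channel. A ball contains at most $m$ such ends, so we can choose them one at a time to be
$10mh$ apart from each other and from the transversals.

Through a point on the side of a channel draw the path that crosses the adjacent channels
perpendicularly, in both directions, until it leaves them. It has length at most $2mh$, and nearby
paths stay at essentially constant distance from it. The paths through the channel ends, and the
transversals, cut the channels into families of parallel paths. Divide each family by further paths
into columns of length between $h/2$ and $h$. Divide the rest of $\Gamma$, between the points already
marked and the crossing points, into arcs with lengths in the same range.

Add a maximal set of points that are at least $h$ from each other and from the marked points. The chords
that bound the region outside the channels have empty diametral balls. They therefore appear in the
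Delaunay triangulation restricted to $S$, which triangulates $S$ because $S$ is nearly flat at this scale
(\cite{AB}, \cite{Chew}). Outside the channels its triangles have sides at least $h/3$ and circumradius at
most $2h$. Their angles are thus at least some absolute $\phi>0$.

Divide each side of these triangles into equal segments of length $(1\pm2\beta)2h/N$. Use $N/2$ segments
at each channel end, and the same number of segments on all the long sides of a column. We check the
hypothesis of Theorem \ref{BMRthm}. Consider two sides at an angle $\phi'\ge\phi$, with segment lengths $a$
and $b$. The point at distance $t=kb$ on the second side lies in the disk on the segment $[ja,(j+1)a]$ of the
first only if
$$ (t-ja)(t-(j+1)a)+(2j+1)\,ta\,(1-\cos\phi')<0 . $$
Since $t$ is within $6\beta t$ of a multiple of $a$, the first term is at least $-6\beta ta$. So the inequality
fails if $6\beta\le1-\cos\phi$. For large $N$ no point is near all three sides, so no point lies in three disks.

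Cut each right triangle given by Theorem \ref{BMRthm} into four, by joining the midpoint of the hypotenuse to the
opposite vertex and to the other two midpoints. The pieces are path simplices, ordered as vertex, midpoint of a
leg, midpoint of the hypotenuse. Their squared legs are the increments of $f$.

For fixed $N$ the subdivided triangles form a compact family up to scale. A mesh of one of them can be carried
affinely to all nearby ones, and (1) and (3) still hold for some $\mu>0$. So finitely many meshes suffice, and
$\mu$ depends only on $N$. Moving the new vertices onto $S$ and $\Gamma$ does not affect this if $\epsilon_0$ is
small. Finally, give the channels the standard meshes that match these boundary points. By (3) in the definition
of rectilinear, their triangles are $C N^2\epsilon$-path simplices, and their slopes increase by at least $c/N^2$.
\end{proof}

The proof gives two further facts. First, the choices along a boundary transversal can be prescribed, subject to
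the inequalities used above. Second, suppose a boundary curve lies on a sphere about a point $o$, of radius much
larger than $h$. Join its edges to $o$ and give $o$ weight $0$. We call this a {\defit fan}. Its triangles are
isosceles, and their centers have barycentric coordinates close to $(\frac12,\frac14,\frac14)$, so they are centered.

\section{The coarse sections and the lenses} \label{Coarse}

Fix $N$, and take $\epsilon$ small enough for Lemma \ref{mesh} with $N$ or $2N$ layers and $m=CNn$. Let $\alpha$ be
small, and let $\Lambda$ be a large power of $L$, to be chosen just before $\delta$. Our mesh size is
$$ h=\min\bigl(\alpha\max(s,r_1),\ \delta r/\Lambda\bigr). $$
From each coarse section remove the bands, and the balls of radius $r_1$ about the points where lines cross it. Let
$\Gamma$ consist of the traces and the boundary curves.

The planes are perpendicular to the section, and two of them at distance $d$ make an angle of at most
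$Cd/s\le C\alpha d/h$. The normal $\nu$ is parallel to them within $Kd/r$, and the boundary curves cross them at right
angles. So $\Gamma$ is rectilinear, with the traces as rails. On even sections we apply Lemma \ref{mesh} at scale $h$
with $N$ layers. On odd sections we apply it at scale $h/2$ with $2N$ layers. The removed disks are filled by fans. We
prescribe the same subdivision, in the coordinate $u$, on the three seams of each ridge.

\begin{lemma} \label{lens}
If $\varrho$ is small enough, each lens has a centered triangulation that matches these meshes and has each tetrahedron
in one closed cell of the arrangement of planes. On the bands it induces a mesh with the properties listed in Lemma
\ref{mesh}.
\end{lemma}

\begin{proof}
We use the local units; on the ridge $h$ is constant up to a factor $1+\varrho$. Divide the quarter circle that generates
a band into equal arcs of length about $h/N$, with endpoints $(y_i,R_i)$. Cut the ridge by the surfaces $y=\pm y_i$ and
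$R=R_i$, and by the surfaces $u={\rm const}$ through the points of the seams that have $f=0$. In coordinates this gives
boxes, except that along the bands we get halves of boxes, cut diagonally. Subdivide each box barycentrically into $48$
path simplices. The diagonal cut is a union of their faces, and on it we see the standard pattern of eight triangles. Map
the vertices into $\reals^3$.

The legs in the $y$ and $R$ directions have lengths between $ch^2/\varrho$ and $h$. Those in the $u$ direction have lengths
between $2^{-CL}$ and $h$. The surfaces $u={\rm const}$ are flat, so
$$ |E_u\cdot E|\le K|E_u|^2|E|\quad(E=E_y,E_R),\qquad
   |E_y\cdot E_R|\le K(|E_y|+|E_u|^2)|E_y||E_R| . $$
Thus the tetrahedra are $K\varrho$-path simplices, and their legs have the coordinate lengths up to factors $1+K\varrho$. Here
$K$ does not depend on $\varrho$.

A vertex is the center of a face of a box. Let $f$ be the sum of the squared half-sides of that face, in coordinates, and let
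$g$ be the same sum without its largest term. With $G(t)=t\log(t/h^2)$, put
$$ w=\frac{f^2}{100h^2}+L^{-2}G(f)+L^{-4}G(g). $$
Consider a path with squared legs $x_1,x_2,x_3$. The first term contributes increasing slopes. The function $G(g)$ has slopes
bounded by $CL$. The slopes of $G(f)$ are also bounded by $CL$. They increase by at least $1$ at the first step and, unless
$x_1$ is the largest of the three, by at least $c$ at the second. If $x_1$ is the largest, they still increase, while $g$ takes
the values $0,0,x_2,x_2+x_3$; so the slope of $G(g)$ increases by at least $1$ at the second step. In all cases the slopes of $w$
increase by at least $cL^{-4}$. If $K\varrho\le L^{-5}$, Lemma \ref{slopes} shows that the ridge is centered with margin
$cL^{-4}$.

On the bands and seams, the last two terms of $w$ change the slopes given by (\ref{weights}) by only $O(1/L)$, which is harmless.
The unit sphere is now triangulated by the base of the ridge and parts of the two sheets. Cone these triangles to the vertex and
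apply Lemma \ref{cone} with $\mu=L^{-5}$.
\end{proof}

Some vertices of a band miss the section by $O(h^2/\varrho)$, but those joined by a cross edge have the same coordinates $y,R$. So
every edge $E$ of a coarse mesh, in the bands or not, satisfies
\begin{equation} \label{chord}
|E\cdot\nu|\le K|E|^2/r
\end{equation}
with $\nu$ evaluated at an endpoint. The same holds for any chord of a fine section.

\section{The fine sections} \label{Fine}

We first set up coordinates near a point $q$ of a fine section. Let $H=\delta/|\nabla z(q)|$, and let $h=h(q)$. Note that
$h/H\le K/\Lambda$, with $K$ independent of $\Lambda$. If we are working in a gap of width $d<h$, let $e_3$ be normal to one of its
planes, and let $e_1$ be the direction of the projection of $\nu(q)$ to that plane. Otherwise put $d=h$ and $e_1=\nu(q)$. Complete
these vectors to an orthonormal frame.

\begin{lemma} \label{frame}
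Let $A\le K$. In the box $|x_1|\le2H$, $|x_2|\le Ah$, $|x_3|\le Ad$ about $q$ we have
$|\nabla z|=(1+O(K\delta))\,\delta/H$ and
\begin{equation} \label{normal}
|\nu\cdot e_2|\le K\delta\,h/H,\qquad |\nu\cdot e_3|\le K\delta\,d/H ,
\end{equation}
where $K$ may depend on $\Lambda$.
\end{lemma}

\begin{proof}
The box has diameter at most $K\delta r$, which gives the first claim. If $h=\delta r/\Lambda$, then $\nu$ varies by at most
$K\delta\le K\delta h/H$ in the box. Otherwise there is a line within $h/\alpha$ of $q$. The field $\nu$ is parallel to that line
along it, so the line's direction is within $Kh/r$ of $e_1$. Hence the whole box is within $Kh$ of the line, and $\nu$ varies by at
most $Kh/r\le K\delta h/H$. If $d<h$, then $\nu\cdot e_3$ vanishes on a plane within $Kd$ of every point of the box, so
$|\nu\cdot e_3|\le Kd/r$.
\end{proof}

We call a displacement {\defit negligible} if its components are at most $K\delta H$, $K\delta h$ and $K\delta d$. By the lemma,
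flowing from a coarse section to the fine section is translation by $\pm He_1$, up to a negligible error.

The {\defit dual graph} of a coarse mesh joins the center of each triangle to the centers of its sides. These centers are its
{\defit nodes}. The dual of an edge lies in the plane through the center of that edge and perpendicular to it. We move the nodes
along the flow to an adjacent fine section, and join them there by arcs cut out by planes parallel to $\nu$. Each fine section thus
carries a graph $D$ from an even mesh and a graph $D'$ from an odd mesh.

In a channel the duals of the cross edges run along the gap; call them {\defit lengthwise}. In the even mesh they lie close to the odd
multiples of $1/(4N)$ of the width of the gap, and in the odd mesh close to the odd multiples of $1/(8N)$. The errors are less than
$1/(50N)$, so lengthwise edges of $D$ and $D'$ stay $cd$ apart. The same is true in a fan that continues a channel.

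\begin{lemma} \label{generic}
There is a small $\eta$, independent of $\Lambda$ and $\delta$, such that after a perturbation of the odd weights the following hold
for objects in the same gap and within $10h/\alpha$ of each other.
\begin{enumerate}
\item The line containing the dual of an odd edge, other than a cross edge, is at least $\eta h$ from each node of $D$.
\item The center of an odd triangle is at least $\eta h$ from each edge of $D$, unless the triangle has a cross edge and the edge of $D$
is lengthwise.
\end{enumerate}
The perturbation does not change the slopes of cross edges, and the odd meshes remain centered with an absolute margin.
\end{lemma}

\begin{proof}
Call two vertices equivalent if they are joined by a path of cross edges. A class has diameter at most $Cnh$. To all the weights in a class
add the same random number, uniform in $[-c\mu^3h^2,c\mu^3h^2]$ and independent for different classes. By Lemma \ref{mesh}(3), slopes change
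by much less than $\mu$.

Edges have length at most $h/\alpha$. So in (1), changing the number at one end by $t$ moves the line by at least $c\alpha t/h$. In (2), if
the triangle has no cross edge, its center can be moved in any direction at such a rate. If it has a cross edge, its center can be moved along
the gap. In that case the gap is narrower than $0.9h$, so the even mesh there is a channel or its fan, and the edges of $D$ that are not
lengthwise cross the direction of the gap at a definite angle.

Hence each condition fails with probability at most $C\eta/\alpha$. Each involves at most three classes, and each class is involved in at most
$(n/\alpha)^C$ conditions. The Lov\'asz local lemma \cite{AS} applies if $\eta$ is small.
\end{proof}

\begin{lemma} \label{finemesh}
Each fine section has a triangulation, centered with an absolute margin, in which the traces and the graphs $D$ and $D'$ are edge paths, up to
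negligible displacements. Its triangles satisfy Lemma \ref{mesh}(1) or lie in fans. There is an $A\le K$, independent of $\Lambda$ and $\delta$,
such that every edge $E$ of a coarse or fine mesh has length at most $Ah$ and satisfies
\begin{equation} \label{short}
h|E\cdot e_2|+d|E\cdot e_3|\le A|E|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\theta$ small compared with $\eta$ and $\epsilon$. Call a place {\defit narrow} if its gap has width $d<\theta h$. There both coarse meshes
are channels or fans, and we make two adjustments.

First, the dual edges that are not lengthwise form paths across the gap. On the coarse section these paths make angles of at most $Cd/h$ with the
normal to the planes. The flow may shear them. We restore the bound by sliding their nodes along the gap. A path crosses at most $n$ consecutive
narrow gaps, so the nodes move by at most $K\delta h$. This is negligible, also in the wider gaps where the path continues.

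Second, between two consecutive rows of vertices of a standard mesh, the lengthwise edges alternate between two heights. This is because the slopes
of the cross edges alternate between approximately $0$ and $1/(200N^2)$ (with $2N$ in place of $N$ for odd meshes). The two heights differ by at
least $cd$, and $\beta$ is small, so the errors in them are much less than their difference. Wherever a lengthwise edge ends at a narrow node, we
extend it to the start of the next edge at the same height. At a fan we extend it radially to the center. Now the narrow part of a gap contains $O(N)$
curves running along it, $cd$ apart and at angles at most $Cd/h$ to its planes. They are crossed by paths that are at least $\eta h/2$ apart, by Lemma
\ref{generic}(1).

Let $\Gamma$ consist of the traces, $D$, $D'$ and the extensions. The dual graphs cross the traces perpendicularly, at points at least $\eta h$ apart.
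Consider the branch points and crossings of $\Gamma$ that are neither narrow nor on a trace. By Lemma \ref{generic} and the margins of the coarse meshes,
each is at least $h/K$ from all the arcs not incident to it, and the arcs incident to it make angles of at least $1/K$. Choose a small $\theta'$, and
remove the ball of radius $\theta'h$ about each of these points and about each point where a line crosses the section. Add the new boundary curves to
$\Gamma$. The arcs of $\Gamma$ meet them radially.

For small $\theta''$, the result is $(CNn,\epsilon)$-rectilinear at scale $\theta''h$. Indeed, two rails can be within $2\theta''h$ of each other only in a
narrow place, or beside one of the balls about a line. In a narrow place all angular errors are at most $Cd/h$. This is less than $\epsilon$, and less than
the bound $c\epsilon d/(\theta''h)$ required in the third condition. Beside a ball about a line the rails are radial, and the conditions hold because
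$\theta''/\theta'$ is small. Apply Lemma \ref{mesh} and fill the holes with fans.

Finally, every edge either has length at least $h/K$, or is a cross edge of length at least $d/K$ that makes an angle of at most $Kd/h$ with $e_3$. This gives
(\ref{short}). None of the constants depends on $\Lambda$ or $\delta$.
\end{proof}

\section{Filling the layers} \label{Layers}

Let $T$ be a coarse mesh and $U$ the mesh on an adjacent fine section. The dual graph of $T$ divides that section into {\defit dual cells}: a region for each
vertex of $T$, a path for each edge, and a point for each triangle. By Lemma \ref{finemesh}, each dual cell is a subcomplex of $U$. For $\sigma\in T$ and each simplex
$\tau$ of its dual cell, form the convex hull $\sigma*\tau$. The tetrahedra obtained are of three kinds: a triangle joined to a vertex, an edge joined to an edge, and
a vertex joined to a triangle. Abstractly they triangulate the product of the section with an interval.

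The weights of $T$ will not be changed. Let $\lambda$ be small compared with $1/A$. From the weight of each vertex $q$ of $U$ we subtract
$$ \omega(q)=(1-2\lambda)\dist(q,S)^2 , $$
where $S$ is the coarse section just below $U$. These same weights are used for the layers on both sides of $U$.

\begin{lemma} \label{layer}
If $\Lambda$ is large enough, and then $\delta$ small enough, all the tetrahedra $\sigma*\tau$ are centered.
\end{lemma}

\begin{proof}
Fix a tetrahedron. It lies over a single gap. Use the frame of Section \ref{Fine} for that gap, at a fine vertex that is not on a line. After enlarging $A$, the
tetrahedron lies in the box of Lemma \ref{frame}. By (\ref{chord}), (\ref{normal}) and (\ref{short}), each of its edges $E$ that belongs to $T$ or $U$ satisfies
\begin{equation} \label{tilt}
H\,|E\cdot e_1|\le K\delta|E|^2 .
\end{equation}
In particular, the inner product of $E$ with a negligible displacement is at most $K\delta|E|^2$. Its inner product with any vector joining two points of the tetrahedron
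is at most $CA^2|E|^2$.

The gradient of $\omega$ at $x$ has length at most $3H$ and is parallel to $\nu(x')$, where $x'$ is the point of $S$ nearest to $x$. Since $\nu$ is Lipschitz and tangent to
the flats, $x'$ is at most twice as far as $x$ from any line or plane. So $\nu(x')$ satisfies (\ref{normal}), and $\omega$ changes by at most $K\delta|E|^2$ along $E$. Hence
$U$ is still centered with an absolute margin $\mu$. Also $\omega=(1-2\lambda+O(K\delta))H^2$ on the tetrahedron.

Now let $\sigma*\tau$ denote any face of the tetrahedron that has vertices on both sections. Choose a spanning tree as follows. In a triangle take its two legs, or the base
and a side if it is in a fan. If $\sigma$ or $\tau$ is an edge, take that edge. Add one long edge from $\sigma$ to $\tau$. The edges of this tree are nearly perpendicular to
each other; when $\sigma$ and $\tau$ are both edges, this is because $\tau$ lies in the dual of $\sigma$. So $\sigma*\tau$ is $CA^2$-tame.

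Let $x$ be the orthogonal projection of $c(\sigma)-c(\tau)$ to the directions of $\tau$, and put
$$ p=c(\tau)-\frac\lambda{1-\lambda}\,x,\qquad c^*=\lambda c(\sigma)+(1-\lambda)p . $$
By Lemma \ref{stable}, the barycentric coordinates of $p$ in $\tau$ differ from those of $c(\tau)$ by at most $A^C\lambda\le\mu/2$. Therefore all the barycentric coordinates of
$c^*$ in $\sigma*\tau$ are at least $\lambda\mu/2$. We show that $c^*$ is almost the center, by comparing powers along the edges of the tree.

For an edge of $\tau$ the powers are equal, since $c^*$ projects to $c(\tau)$.

For an edge $E$ of $\sigma$ they differ by $2(1-\lambda)(p-c(\sigma))\cdot E$. The point $p$ lies in the dual cell of $\sigma$. So, up to $\pm He_1$ and a negligible displacement,
it is a point of the plane through $c(\sigma)$ perpendicular to $E$. By (\ref{tilt}) the difference is at most $K\delta|E|^2$.

For the long edge, the powers of $c^*$ at the coarse and fine ends are
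$$ (1-\lambda)^2H^2\qquad\text{and}\qquad\lambda^2H^2+(1-2\lambda)H^2 , $$
up to errors of at most $K\delta H^2+A^Ch^2$. The two main terms are equal.

By Lemma \ref{stable}, the barycentric coordinates of the center differ from those of $c^*$ by at most
$$ A^C\bigl(K\delta+h^2/H^2\bigr). $$
Since $h/H$ is at most $1/\Lambda$ times a constant independent of $\Lambda$, we can make the second term less than $\lambda\mu/8$ by choosing $\Lambda$. We then do the same for
the first term by choosing $\delta$.
\end{proof}

\section{Completing the proof} \label{Finish}

The parameters were chosen in the order: $\varrho$ and the sweep, then $\alpha$, $\eta$, $\theta$, $\theta'$, $\theta''$, $\lambda$, $\Lambda$, and last $\delta$. Each is a fixed
power of $L$. We now have centered tetrahedra in every lens and every layer, with one weight for each vertex. It remains to check that they form a conforming triangulation, and
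to count them.

Abstractly, the lenses and layers form a triangulation of $\reals^3$. Consider the map that is linear on each simplex and sends the vertices to their positions. It preserves the
orientation of every tetrahedron. In the ridges and cones this is clear. In a layer it holds because, under projection along $e_1$, the triangles of $T$ and $U$ keep their
orientation, and each dual path crosses its edge in the correct direction. The map is at bounded distance from the homeomorphism given by the flow, so it is proper and has degree
one. A simplicial map of a manifold that preserves the orientation of every top simplex is open. An open map of degree one with this property is injective, since two points with
the same image would give an open set covered twice. So we have a genuine triangulation.

If $\tau$ lies in the dual cell of $\sigma$, then $\sigma$ and $\tau$ lie over the same gap, so their vertices belong to one closed cell of the arrangement. The cells are convex,
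so $\sigma*\tau$ lies in that cell. The same holds in the lenses by Lemma \ref{lens}. Thus no plane meets the interior of a tetrahedron. In particular, the tetrahedra inside the
cube triangulate the cube.

Each box of dimensions $H\times h\times h$, as in Lemma \ref{frame}, meets at most $K$ tetrahedra, because it meets at most $n+1$ gaps and each channel has a bounded number of
layers. Each of the $O(n^3)$ lenses contains at most $K$ tetrahedra. Since $H\ge r/K$ and $h\ge\max(s,r_1)/K$, the total number in the cube is at most
$$ K+K\int\frac{dx}{r\,\max(s,r_1)^2} , $$
where the integral is over a ball of fixed radius. The part where $s=r$ contributes $O(\log(1/r_0))$ for each point of $V$, plus $O(1)$. For the rest, integrate first in the planes
perpendicular to the nearest line, and then along that line. Each line contributes at most $C|V|\log(1/r_1)\log(1/r_0)$. Both logarithms are $O(L)$, so the total is $L^{O(1)}$.

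Lemma \ref{flags} now gives a triangulation by $L^{O(1)}$ path tetrahedra. This proves Theorem \ref{Planes}, and with it Theorem \ref{Main}.

\end{document}
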